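\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{thmtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[nameinlink, capitalise]{cleveref}

\newcommand{\dd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Int}{int}

\declaretheorem[style=plain, name=Theorem, numberwithin=section]{thm}
\declaretheorem[style=plain, name=Proposition, sibling=thm]{prp}
\declaretheorem[style=plain, name=Corollary, sibling=thm]{cor}
\declaretheorem[style=plain, name=Lemma, sibling=thm]{lma}
\declaretheorem[style=definition, name=Remark, sibling=thm]{rmk}
\numberwithin{equation}{section}

\title{Nearby Lagrangians and $s$-cobordisms of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
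\begin{abstract}
Let $X$ be a compact smooth $4$-manifold with arbitrary fundamental group. We prove that every $4$-manifold which is smoothly $s$-cobordant to $X$ embeds in $T^\ast X$ as an exact Lagrangian. The proof replaces the Whitney trick by a cancellation of Lagrangian intersection points which only requires a concordance of attaching circles. As an application, we determine all diffeomorphism types of closed exact Lagrangians in $T^\ast X$ for a class of fundamental groups containing many hyperbolic groups. We also find a surface in $S^4$ whose unit conormal has infinitely many exact Lagrangian fillings that are homeomorphic and pairwise non-diffeomorphic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this paper we study which smooth $4$-manifolds occur as exact Lagrangians in a given cotangent bundle. We show that the answer only depends on the $s$-cobordism class. No condition on the fundamental group is needed, in contrast to Freedman's topological $s$-cobordism theorem.

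Let $X_0$ be a compact connected smooth $4$-manifold. It may have boundary and need not be orientable. Equip $T^\ast X_0$ with the Liouville form $\lambda = p\,dq$ and the projection $\pi \co T^\ast X_0 \to X_0$. An \emph{$s$-cobordism} from $X_0$ to $X_1$ is a compact $5$-manifold $W$ with
\[
\dd W = X_0 \cup (\dd X_0 \times [0,1]) \cup X_1
\]
such that both inclusions $X_i \to W$ are simple homotopy equivalences. It is smooth unless we say otherwise. It identifies collars of $\dd X_0$ and $\dd X_1$, and it defines a homotopy equivalence $f_W \co X_1 \to X_0$ relative to the boundary. Our main result is the following.

\begin{thm}[\cref{prp:doubling} and \cref{prp:embedding}]\label{thm:A}
Let $W$ be an $s$-cobordism from $X_0$ to $X_1$. There is an exact Lagrangian embedding $\iota \co X_1 \to T^\ast X_0$ such that $\pi \circ \iota$ is homotopic to $f_W$ relative to the boundary.

Moreover, near $\dd X_1$ the map $\iota$ is the inclusion of the zero section and a primitive of $\iota^\ast \lambda$ vanishes.
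\end{thm}

The outline of the proof is as follows. We first show that $X_1$ is obtained by cutting $X_0$ along a $3$-manifold $Y$ and inserting the double of a cobordism $V$. This cobordism consists of $1$-handles and $2$-handles which cancel up to homotopy, but in general not up to isotopy. By an $h$-principle, $V$ embeds in $T^\ast X_0$ as a Lagrangian which meets the zero section exactly along $Y$. We would like to obtain the double from $V$ and a parallel copy of $V$. The obvious parallel copy is the graph of the differential of a Morse function, and it meets $V$ once for each handle.

The key point is to remove these intersection points without creating double points. The attaching link of the $2$-handles is concordant to a link in cancelling position. This gives embedded disks along which one would like to lower the Morse function, but the function is not monotone on these disks. We therefore let the lowered part of the graph split off as a separate sheet. This sheet can be tilted independently of the rest of the graph, and a small tilt carries it across the concordance. The construction is explicit, see \cref{sub:model}.

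\subsection{Applications}
A closed exact Lagrangian in the cotangent bundle of a closed manifold is homotopy equivalent to the base \cite{Abo12b,Kra13}. For the following fundamental groups, \cref{thm:A} shows that this is the only restriction on its diffeomorphism type.

\begin{thm}[\cref{sub:classification}]\label{thm:B}
Let $X$ be a closed connected smooth $4$-manifold with $H_1(X;\Z/2) = 0$. Assume that $\pi_1(X)$ is either cyclic, or a hyperbolic group whose classifying space is a finite $2$-complex. Then a closed connected smooth $4$-manifold admits an exact Lagrangian embedding in $T^\ast X$ if and only if it is homotopy equivalent to $X$.
\end{thm}

The non-trivial groups of the second kind contain free groups of rank two, so Freedman's theorem does not apply to them. For general fundamental groups we have the following finiteness statement.

\begin{thm}[\cref{sub:smoothings}]\label{thm:C}
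Let $X$ be a compact connected topological $4$-manifold, with a fixed smooth structure near $\dd X$. The smoothings of $X$ can be divided into at most $|H_1(X;\Z/2)|$ classes in such a way that, for any $X_0$ and $X_1$ in the same class, $X_1$ admits an exact Lagrangian embedding in $T^\ast X_0$ which is standard near the boundary.
\end{thm}

It follows that every finitely presented group is the fundamental group of a closed $4$-manifold whose cotangent bundle contains infinitely many pairwise non-diffeomorphic closed exact Lagrangians, see \cref{cor:all_groups}.

Let $K \subset S^4$ be a closed surface and let $\varLambda_K \subset ST^\ast S^4$ be its unit conormal. The complement of $K$ is an exact Lagrangian filling of $\varLambda_K$. By \cref{thm:C}, the complement of an exotic copy of $K$ can fill the same Legendrian.

\begin{thm}[\cref{sub:conormals}]\label{thm:D}
There is a closed connected surface $K \subset S^4$ such that $\varLambda_K$ has infinitely many exact Lagrangian fillings in $T^\ast S^4$ which are all homeomorphic to $S^4 \smallsetminus K$ and pairwise non-diffeomorphic.
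\end{thm}

\subsection{Relation to other results}
Arnold's nearby Lagrangian conjecture predicts that a closed exact Lagrangian $L \subset T^\ast X$ is Hamiltonian isotopic to the zero section. Its weak form predicts that $L$ is diffeomorphic to $X$. Abouzaid--Kragh proved that $L \to X$ is a simple homotopy equivalence \cite{AK18}. In high dimensions some exotic spheres are known not to embed in the cotangent bundle of the standard sphere \cite{Abo12a,EKS16}. A recent preprint \cite{OAI26} gives a counterexample to the conjecture in very high dimension, in which $L$ is diffeomorphic to the base. \Cref{thm:A} concerns the weak form. It says that every pair of non-diffeomorphic $s$-cobordant closed $4$-manifolds is a counterexample.

Simply connected $h$-cobordant $4$-manifolds differ by a twist along a contractible submanifold \cite{CFHS96,Mat96,Kir96}. In \cref{sec:topology} we adapt the method of these papers, and of \cite[Section 7.1]{FQ90}, to obtain the statement we need for arbitrary fundamental groups. The concordances we use come from the concordance version of the light bulb trick, due to Yildiz \cite{Yil18} and Davis--Nagel--Park--Ray \cite{DNPR18}.

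Cancelling two critical points by lowering the function along a descending disk is classical, see \cite{Lau14}. The relation between Lagrangian intersections and Morse theory with auxiliary variables is developed in \cite{EG98}. With enough auxiliary variables the Whitney trick becomes available, but the resulting Lagrangian is in general only immersed. What is needed here is a way to keep it embedded.

\begin{rmk}
\Cref{thm:A} gives exact embeddings of small disk cotangent bundles of $X_0$ and $X_1$ into each other's cotangent bundles. We do not prove that $T^\ast X_0$ and $T^\ast X_1$ are symplectomorphic. Likewise, we do not decide whether exotic surfaces have Legendrian isotopic conormals.
\end{rmk}

\subsection{Organization of the paper}
In \cref{sec:topology} we define cancelling cobordisms and express $X_1$ in terms of $X_0$ and such a cobordism $V$. In \cref{sec:displacement} we construct a parallel copy of $V$ which misses the zero section of $T^\ast V$. These two sections are independent of each other, and we combine them in \cref{sec:embedding} to prove \cref{thm:A}. The applications are proved in \cref{sec:applications}. \Cref{sec:concordance} contains the concordance lemma.

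\section{Cancelling cobordisms and $s$-cobordisms}\label{sec:topology}
The goal of this section is to describe one end of an $s$-cobordism in terms of the other. The argument is purely topological. Corners are smoothed without further mention.

\subsection{Cancelling cobordisms}
A \emph{$1$-handlebody} is a compact connected manifold built from $0$-handles and $1$-handles. It need not be orientable. In dimension at least $4$, the inclusion of its boundary is an isomorphism on fundamental groups.

Let $N$ be a closed connected $3$-manifold. Attach $m$ one-handles to the top of $N \times [0,1]$. Let $N'$ be the new upper boundary and let $S_1,\ldots,S_m \subset N'$ be the belt spheres. We say that a link $K^0 = K^0_1 \cup \cdots \cup K^0_m \subset N'$ is \emph{in cancelling position} if $K^0_i$ meets $S_i$ transversely in one point and is disjoint from $S_j$ for $j \neq i$. Now attach $m$ two-handles along a framed link $K_1 \cup \cdots \cup K_m \subset N'$. We obtain a cobordism $V$ from $N$ to a connected $3$-manifold $Y$. We call $V$ a \emph{cancelling cobordism} if there is a link $K^0$ in cancelling position such that each $K_i$ is homotopic to $K_i^0$ in $N'$.

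In this case $N \to V$ is a homotopy equivalence. Poincar\'e--Lefschetz duality then gives
\begin{equation}\label{eq:acyclic}
H^\ast(V,Y;G) = 0 \quad \text{for every abelian group } G\, .
\end{equation}

Suppose that $X_0 = X^\circ \cup_Y C_0$, where $\dd X_0 \subset X^\circ$ and $\dd C_0 = Y$. Then we define
\begin{equation}\label{eq:double}
\widehat X = X^\circ \cup_Y V \cup_N V \cup_Y C_0\, .
\end{equation}
A map $g \co V \to X_0$ extending the inclusion of $Y$ induces a map $\widehat g \co \widehat X \to X_0$. It is the inclusion on $X^\circ$ and on $C_0$, and it equals $g$ on both copies of $V$.

\begin{prp}\label{prp:doubling}
Let $W$ be an $s$-cobordism from $X_0$ to $X_1$. There are a decomposition $X_0 = X^\circ \cup_Y C_0$, a cancelling cobordism $V$ and a map $g$ as above, and a diffeomorphism $\varTheta \co X_1 \to \widehat X$ which is the identity near the boundary, such that $\widehat g \circ \varTheta$ is homotopic to $f_W$ relative to the boundary.
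\end{prp}

\subsection{The middle level}
Write $\varGamma = \pi_1(W)$. We start from the usual normal form of a $5$-dimensional $s$-cobordism, which holds for every fundamental group, see \cite[Section 7.1]{FQ90} and \cite[Chapter 20]{BKKPR21}. Namely, $W$ has a handle decomposition with only $2$-handles and $3$-handles, whose boundary matrix over $\Z[\varGamma]$ is the identity.

Let $Z$ be the middle level. It contains two families
\[
A = A_1 \sqcup \cdots \sqcup A_n\, , \qquad B = B_1 \sqcup \cdots \sqcup B_n
\]
of disjoint framed embedded spheres, and $W$ is obtained from $Z \times [0,1]$ by attaching $3$-handles along $A \times \{0\}$ and $B \times \{1\}$. Surgery on $A$ gives $X_0$ and surgery on $B$ gives $X_1$. The equivariant intersection number of $A_j$ and $B_i$ is $1 \in \Z[\varGamma]$ if $i = j$, and $0$ otherwise. We always assume that $A$ and $B$ are transverse. The next lemma is an argument of Casson \cite{Cas86}.

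\begin{lma}\label{lma:negligible}
After an isotopy of $B$, the map $\pi_1(Z \smallsetminus (A \cup B)) \to \pi_1(Z) = \varGamma$ is an isomorphism.
\end{lma}
\begin{proof}
The map is surjective. Denote its kernel by $\mathcal K$. The space $Z \smallsetminus A$ is the complement of a union of circles in $X_0$, so $\pi_1(Z \smallsetminus A) \to \varGamma$ is an isomorphism. Hence $\mathcal K$ is normally generated by the meridians of $B$. In the same way it is normally generated by the meridians of $A$.

The abelianization of $\mathcal K$ is $H_1(Z \smallsetminus (A \cup B);\Z[\varGamma])$. This is the cokernel of the map $\pi_2(Z) \to \Z[\varGamma]^{2n}$ given by the equivariant intersection numbers with the spheres $A_j$ and $B_i$. The spheres themselves are mapped to a basis, so $\mathcal K$ is perfect. Since $\mathcal K$ is normally generated by finitely many elements, it is therefore normally generated by finitely many commutators of a conjugate of a meridian of $A$ with a conjugate of a meridian of $B$.

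A finger move of $B$ through $A$ along a suitable arc divides the fundamental group of the complement by any prescribed such commutator \cite[Lecture I]{Cas86}. It is an isotopy of $B$ in $Z$. Finitely many finger moves therefore kill $\mathcal K$.
\end{proof}

The isotopy does not change equivariant intersection numbers. So we can choose a point $p_j \in A_j \cap B_j$ for each $j$, and divide the remaining points of $A \cap B$ into pairs $(p,p')$ with the following properties. The points $p$ and $p'$ lie on the same two spheres $A_j$ and $B_i$. The loop going from $p$ to $p'$ in $A_j$ and back in $B_i$ is contractible in $Z$. The two points have opposite signs.

\subsection{A subcobordism with free fundamental group}

\begin{lma}\label{lma:subcobordism}
There is a compact submanifold $U \subset W$ of codimension zero, disjoint from $\dd X_0 \times [0,1]$, with the following properties. Here $C_i = U \cap X_i$.
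\begin{enumerate}[(1)]
\item The closure of $W \smallsetminus U$ is a product cobordism $X^\circ \times [0,1]$.
\item We have $C_1 = H \cup_N V$, where $H$ is a $4$-dimensional $1$-handlebody and $V$ is a cancelling cobordism from $N = \dd H$ to $Y = \dd C_1$.
\item The manifold $U$ is a $5$-dimensional $1$-handlebody, and $\pi_1(H) \to \pi_1(U)$ is an isomorphism.
\end{enumerate}
\end{lma}
\begin{proof}
We may assume that $n \geq 1$. Join the components of $A \cup B$ by arcs, and let $P \subset Z$ be a regular neighborhood of the resulting connected complex. In each $A_j$ choose an embedded star which joins a central point to the points of $A_j \cap B$. Any cyclic order of the edges can be realized. We choose one in which the two points of each pair are adjacent.

Then $P$ is obtained from the neighborhoods $B_i \times D^2$ by adding the following handles:
\begin{itemize}
\item a $0$-handle at the center of each star;
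\item a $1$-handle $e_p$ for each $p \in A_j \cap B_i$, running from the $0$-handle of $A_j$ to $B_i \times D^2$;
\item a $1$-handle for each connecting arc;
\item a $2$-handle for each $j$, whose core is the rest of $A_j$.
\end{itemize}
Let $P_1 \subset X_1$ be the result of surgery on $B$ in $P$. Thus each $B_i \times D^2$ is replaced by $D^3 \times S^1$, which we regard as a $0$-handle together with a $1$-handle $\beta_i$. In $P_1$, the $2$-handle of $A_j$ is attached along the edge loop
\begin{equation}\label{eq:word}
e_{p_j} \beta_j^{\pm 1} e_{p_j}^{-1} \prod_{(p,p')} \left(e_p \beta_i^{\pm 1} e_p^{-1}\right)\left(e_{p'} \beta_i^{\mp 1} e_{p'}^{-1}\right)\, .
\end{equation}
The product is over the pairs on $A_j$, and $B_i$ is the other sphere containing the pair.

For each pair choose a knot in $\dd P_1 = \dd P$ which avoids the $2$-handles and represents the edge loop $e_p e_{p'}^{-1}$ in the union of the $0$-handles and $1$-handles of $P_1$. Choose these knots disjoint. By the choice of the pairs they are contractible in $W$, and hence in $Z$. By \cref{lma:negligible} they bound disks $D_{p,p'}$ in $Z \smallsetminus \Int P$. We take the union of the disks to be immersed with transverse double points. Let $Z'$ be the union of $P$ with a regular neighborhood of the disks, and let $U$ be the union of $Z' \times [0,1]$ with all the $3$-handles. Then (1) holds.

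We now prove (2). Join each double point of the disks to $\dd P$ by two arcs, one on each sheet, with all arcs otherwise disjoint. The two arcs at a double point form the core of a $1$-handle. What is left of $D_{p,p'}$ is the core of a $2$-handle. Its attaching loop differs from $e_p e_{p'}^{-1}$ only by paths which go out along an arc and straight back. So $C_1$ is obtained from a $1$-handlebody $H^+$ by attaching $2$-handles along loops homotopic to the loops $e_p e_{p'}^{-1}$ and \eqref{eq:word}.

Modulo the relations $e_{p'} = e_p$, the loop \eqref{eq:word} is conjugate to $\beta_j^{\pm 1}$. After sliding the $2$-handle of $A_j$ over the $2$-handles $D_{p,p'}$, we may therefore assume that its attaching circle is homotopic to $\beta_j^{\pm 1}$ in $H^+$. Let $H$ be obtained from $H^+$ by omitting the $1$-handles $\beta_j$, and the $1$-handle $e_{p'}$ of each pair. It is connected because $e_p$ and $e_{p'}$ join the same $0$-handles. The $2$-handles are in bijection with the omitted $1$-handles. Each attaching circle is homotopic in $H^+$, and hence in $\dd H^+$, to a circle which passes once over the corresponding $1$-handle and over no other omitted one. Pushing $H$ into the interior of $C_1$ gives (2).

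We turn to (3). The union of $B_i \times D^2 \times [0,1]$ with the $3$-handle along $B_i$ is a $5$-ball. The $3$-handle along $A_j$ cancels the $2$-handle of $A_j$ in $P \times [0,1]$. Therefore $U$ is obtained from a $5$-dimensional $1$-handlebody by attaching $2$-handles along circles homotopic to the loops $e_p e_{p'}^{-1}$. Homotopic links in a $4$-manifold are isotopic, so these $2$-handles cancel the $1$-handles $e_{p'}$. Hence $U$ is a $1$-handlebody.

Finally, $U$ is obtained from $C_1 \times [0,1]$ by attaching $2$-handles along the circles $\beta_j$, followed by $3$-handles. These circles are contractible in $C_1$. So $\pi_1(H) \cong \pi_1(C_1) \cong \pi_1(U)$.
\end{proof}

\begin{proof}[Proof of \cref{prp:doubling}]
Let $H' = \dd U \smallsetminus \Int H$. Absorbing the collar $Y \times [0,1]$, we have $H' = V \cup_Y C_0$. We claim that there is a diffeomorphism $H \to H'$ which is the identity on $N$.

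By \cref{lma:subcobordism} we can write $U = H_0 \times [0,1]$ for a $4$-dimensional $1$-handlebody $H_0$. Then $\dd U$ is the double of $H_0$, and both $H$ and $H_0 \times \{0\}$ carry $\pi_1(\dd U)$ isomorphically. Give each of them a single $0$-handle, and make the two $0$-handles agree by an isotopy. Any two bases of a free group are related by Nielsen moves. So after sliding the $1$-handles of $H$, their cores are homotopic, relative to the $0$-handle, to those of $H_0 \times \{0\}$. Homotopic systems of arcs in a $4$-manifold are isotopic. Hence an ambient isotopy of $\dd U$ takes $H$ to $H_0 \times \{0\}$, and the claim follows.

We obtain a diffeomorphism
\[
\varTheta \co X_1 = X^\circ \cup_Y V \cup_N H \longrightarrow X^\circ \cup_Y V \cup_N H' = \widehat X\, .
\]
Choose a retraction $r \co W \to X_0$ which is the projection on $X^\circ \times [0,1]$, and put $g = r|_V$. Then $f_W = r|_{X_1}$. The two maps $H \subset U$ and $H \to H' \subset U$ are homotopic relative to $N$, since $U$ is aspherical and $H$ is obtained from $N$ by attaching cells of dimensions $3$ and $4$. Composing the homotopy with $r$ shows that $\widehat g \circ \varTheta$ is homotopic to $f_W$.
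\end{proof}

\section{Cancelling Lagrangian intersections along a concordance}\label{sec:displacement}
This section is dedicated to the proof of the following proposition.

\begin{prp}\label{prp:displacement}
Let $V$ be a cancelling cobordism from $N$ to $Y$. There are a Morse function $h$ on the cobordism $V$, with minimum along $N$ and maximum along $Y$, and an exact Lagrangian embedding $V \to T^\ast V$ which agrees with the section $dh$ near $\dd V$ and is disjoint from the zero section.
\end{prp}

In \cref{sub:model} we describe a Lagrangian in $T^\ast \R^4$. In \cref{sub:disks} we find charts in $V$ into which it can be inserted. In \cref{sub:tilt} we translate it in the fibers and check that the result is embedded and misses the zero section.

\subsection{The local model}\label{sub:model}
We use coordinates $(x,y,q) \in \R \times \R \times \R^2$ on $\R^4$. All functions below are smooth.

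Choose $u \co \R \to \R$ whose only critical points are $0$ and $1$, such that
\[
u(x) = x^2 \ \text{ for } x \leq \tfrac{1}{10}\, , \qquad u(x) = 3-(x-1)^2 \ \text{ near } 1\, , \qquad u(x) = 4-x \ \text{ for } x \geq 2\, .
\]
Define
\[
h_0(x,y) = u(x) - y^2\, .
\]
It has a saddle at $(0,0)$ with value $0$, and a local maximum at $(1,0)$ with value $3$.

Choose $\kappa \co \R \to [0,1)$ with $\kappa(t) = 0$ for $t \leq 0$ and $\kappa'(t) > 0$ for $t > 0$. Next choose $\delta_0 \co \R \to \R$ such that
\begin{itemize}
\item $\delta_0' > 0$ on $(-\infty,2]$, with $\delta_0(-\frac12) = -1$ and $\delta_0(0) = 1$;
\item $\kappa(1)\delta_0' > u'$ on $[0,1]$;
\item $\delta_0'$ is non-increasing on $[2,\frac52]$ and equals $-\frac12$ on $[\frac52,\infty)$.
\end{itemize}
Considering the intervals $(-\infty,0)$, $[0,1]$, $(1,2]$ and $[2,\infty)$ separately, we see that
\begin{equation}\label{eq:no_critical}
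u'(x) - \kappa(\delta_0(x))\,\delta_0'(x) < 0 \quad \text{for all } x\, .
\end{equation}
Define
\[
\delta(x,y) = \delta_0(x) - \tfrac12 y^2\, , \qquad \varDelta = \{\delta \geq -1\} \subset \R^2\, .
\]
The set $\varDelta$ is a compact disk in $\{x \geq -\frac12\}$ which contains both critical points of $h_0$ in its interior.

Choose a non-decreasing function $\zeta \co \R \to [0,\infty)$ which vanishes for $x \leq \frac52$, and which equals a constant larger than $\max \delta$ for $x \geq \frac{11}{4}$. Fix $t_0 > 0$ so small that
\begin{equation}\label{eq:t0}
\kappa(2t_0) \max \zeta' < \tfrac14\, .
\end{equation}
Let $\chi \co \R \to [0,1]$ equal $1$ for $t \leq t_0$ and $0$ for $t \geq 2t_0$. Put $\vartheta(t) = \int_0^t \kappa'(\tau)\chi(\tau)\,d\tau$. This function is non-decreasing, and $0 \leq \vartheta \leq \kappa(2t_0)$.

For $\sigma \in [0,1]$ and $\varepsilon > 0$ define
\[
\varphi_\sigma(x,y,t) = \delta(x,y) - t - \sigma\zeta(x)\chi(t)\, , \qquad \varSigma_\sigma = \left\{(x,y,q,t) \in \R^4 \times \R \;\middle|\; |q|^2 = \varepsilon \varphi_\sigma(x,y,t)\right\}\, .
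\]
We map $\varSigma_\sigma$ to $T^\ast \R^4$ by sending $(x,y,q,t)$ to the covector
\begin{equation}\label{eq:covector}
\alpha_\sigma = -\kappa(t)\,d\delta + \sigma\zeta'(x)\vartheta(t)\,dx + \frac{2\kappa(t)}{\varepsilon}\, q \cdot dq
\end{equation}
at the point $(x,y,q)$.

\begin{lma}\label{lma:model}
The sets $\varSigma_\sigma$ form a smooth family of hypersurfaces, and each $\alpha_\sigma$ is a proper exact Lagrangian embedding. Over the complement of the compact set
\[
Q_\varepsilon = \left\{\delta \geq 0,\ |q|^2 \leq \varepsilon \max \delta\right\} \subset \R^4
\]
its image is the zero section, and it has a primitive which vanishes there.
\end{lma}
\begin{proof}
If $x \leq \frac52$ or $t \leq t_0$, then $\dd_t \varphi_\sigma = -1$. If $x \geq \frac52$, then $\dd_x \varphi_\sigma \leq -\frac12$. So the defining equation of $\varSigma_\sigma$ is regular. Consider the function
\[
z = \frac{\kappa(t)}{\varepsilon}|q|^2 - \int_0^t \kappa'(\tau)\varphi_\sigma(x,y,\tau)\,d\tau\, .
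\]
Its differential is $\alpha_\sigma + \kappa'(t)\left(|q|^2/\varepsilon - \varphi_\sigma\right)dt$, and the last term vanishes on $\varSigma_\sigma$. Hence $\lambda$ pulls back to $dz$.

Suppose that two points of $\varSigma_\sigma$ with parameters $t < t'$ lie over the same point $(x,y,q)$. Then $\varphi_\sigma$ is not strictly monotone on $[t,t']$, so $x > \frac52$ and $t' > t_0$. For $x \geq \frac52$ we have
\begin{equation}\label{eq:px}
\alpha_\sigma(\dd_x) = \tfrac12 \kappa(t) + \sigma\zeta'(x)\vartheta(t)\, .
\end{equation}
This is non-decreasing in $t$, and has positive $t$-derivative for $t > 0$. So the two covectors are different. Similarly, the projection $\varSigma_\sigma \to \R^4$ can only fail to be an immersion where $\dd_t \varphi_\sigma = 0$. There its kernel is spanned by $\dd_t$, and \eqref{eq:px} has positive $t$-derivative. Thus $\alpha_\sigma$ is an injective immersion. It is proper because $t$ is bounded over bounded subsets of $\R^4$.

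Finally, $\varphi_\sigma \leq \delta$ for $t \geq 0$. So over a point outside $Q_\varepsilon$ there is no point of $\varSigma_\sigma$ with $t \geq 0$, and there is exactly one with $t < 0$. At this point $\alpha_\sigma$ and $z$ vanish.
\end{proof}

We will use $\varSigma_1$. For $x > \frac{11}{4}$ and $0 \leq t \leq t_0$ we have $\varphi_1 < 0$. So the part of $\varSigma_1$ over $\{x > \frac{11}{4}\}$ is a disjoint union of two open sets. The one with $t < 0$ is mapped onto the zero section. We call the other one the \emph{detached sheet}, and denote it by
\[
\mathcal T = \varSigma_1 \cap \left\{x > \tfrac{11}{4},\ t > t_0\right\}\, .
\]
Let $v = \dd_y - 2y\,\dd_x$. For $x > \frac{11}{4}$ we have $dh_0(v) = d\delta(v) = 0$ and $\zeta' = 0$. Therefore
\begin{equation}\label{eq:detached}
\alpha_1(v) = 0 \quad \text{and} \quad \alpha_1(\dd_x) > \tfrac12 \kappa(t_0) \qquad \text{on } \mathcal T\, .
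\end{equation}

\subsection{Disks through the critical points}\label{sub:disks}
The level set $h_0^{-1}(1)$ consists of a line $\ell \subset \{x < 0\}$ and a circle $O \subset \{x > 0\}$. The circle contains the arc
\[
J = \left\{(3-y^2,y) \;\middle|\; |y| \leq \tfrac14\right\}\, .
\]
Fix a compact neighborhood $R$ of $J$ in $\{x > \frac{11}{4}\} \cap \Int \varDelta$.

Choose $T$ such that $h_0 > -T$ on $\varDelta$. Let $h \co V \to [-T,4]$ be a Morse function inducing the given handle decomposition, with $h^{-1}(-T) = N$ and $h^{-1}(4) = Y$. We place the critical points $a_1,\ldots,a_m$ of index $1$ at level $0$, and the critical points $b_1,\ldots,b_m$ of index $2$ at level $3$. Thus $N' = h^{-1}(1)$.

\begin{lma}\label{lma:charts}
For every $c > 0$ there are $\rho > 0$ and embeddings $E_i \co \varDelta \times D^2_\rho \to \Int V$ for $1 \leq i \leq m$, with disjoint images, such that $E_i(0,0,0) = a_i$ and $E_i(1,0,0) = b_i$, and such that the functions
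\[
\eta_i = h \circ E_i - h_0 - |q|^2
\]
are supported in $R \times D^2_\rho$ and satisfy $|d\eta_i(v)| < c$.
\end{lma}
\begin{proof}
Choose Morse charts in which $h = x^2 - y^2 + |q|^2$ near $a_i$, and $h = 3-(x-1)^2 - y^2 + |q|^2$ near $b_i$. Let $\xi$ be a gradient-like vector field which is the Euclidean gradient in these charts and whose descending disks meet $N'$ in the attaching link. On $\R^2$ we use the Euclidean gradient of $h_0$. We first construct the restrictions $e_i = E_i|_{\varDelta \times \{0\}}$.

\emph{Step 1: below level $1$.} The chart at $a_i$ embeds a neighborhood of the origin of $\R^2$ in $V$, preserving levels and trajectories. Following trajectories upwards, we get embeddings into $N'$ of two short arcs, one in $\ell$ and one in $O$, centered at the points where the ascending trajectories of the saddle reach level $1$. Each arc crosses the belt sphere $S_i$ transversely once.

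Let $K^0$ be a link in cancelling position to which the attaching link is homotopic. After an isotopy, and after shrinking the arcs, we may parametrize $K_i^0$ by $O$ so that the parametrization extends the embedding of the short arc in $O$. We extend the embedding near the center of the other arc to all of $\ell$, by compressing $\ell$ into that arc. This gives $m$ disjoint embeddings $h_0^{-1}(1) \to N'$, which meet the belt spheres only at the two centers.

We extend them downwards to maps $e_i^0$ on $\{-T < h_0 \leq 1\}$ by requiring that levels and trajectories are preserved. Near the saddle this agrees with the chart. Near the $y$-axis it is obtained from the chart by flowing downwards, and this also defines it on the $y$-axis. So the $e_i^0$ are injective immersions with disjoint images, and $h \circ e_i^0 = h_0$.

\emph{Step 2: inserting the concordance.} We apply \cref{lma:concordance} with $I = O \smallsetminus \Int J$. The isotopy of the attaching link in that lemma is realized by changing $\xi$ between the levels $1$ and $3$. We get disjoint embeddings
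\[
(k_i,l_i) \co O \times [0,1] \longrightarrow N' \times [0,1]\, ,
\]
which are products near both ends and over $I$, and which go from $K_i^0$ at the bottom to $K_i$ at the top.

Let $\mu > 0$ be small. Use the flows to identify $h^{-1}[1-\mu,1]$ with $N' \times [1-\mu,1]$, and the component of $h_0^{-1}[1-\mu,1]$ containing $O$ with $O \times [1-\mu,1]$. On this annulus put
\[
e_i(\theta,\, 1-\mu+\mu\tau) = \left(k_i(\theta,\tau),\ 1-\mu+\mu\, l_i(\theta,\tau)\right)\, .
\]
Where $h_0 \leq 1-\mu$, put $e_i = e_i^0$. On the disk bounded by $O$, let $e_i$ be a level preserving diffeomorphism onto the part of the descending disk of $b_i$ above $N'$. We choose it to extend the parametrization of $K_i$, to preserve trajectories near $O$, and to agree near $(1,0)$ with the Morse chart, up to a reflection of $y$. This is possible because every diffeomorphism of a circle is isotopic to the identity or to a reflection.

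Since $h_0 \leq \frac14$ on $\varDelta \cap \{x \leq 0\}$, we have now defined disjoint embeddings $e_i$ of a neighborhood of $\varDelta$. The function $h \circ e_i - h_0$ vanishes outside $R_\mu = J \times [1-\mu,1]$, which lies in $\Int R$ for small $\mu$. On $R_\mu$ it equals $\mu\,(l_i(\theta,\tau) - \tau)$. The vector field $v$ is tangent to the level sets of $h_0$, so $d\tau(v) = 0$, and $d\theta(v)$ is bounded independently of $\mu$. Hence the derivative of $h \circ e_i - h_0$ along $v$ is $O(\mu)$. Fix $\mu$ so that its absolute value is less than $c$.

\emph{Step 3: thickening.} The normal bundle of the disk $e_i$ is trivial. Choose disjoint tubular neighborhoods $E_i'$ which agree with the Morse charts near the critical points, up to orthogonal transformations of $q$. Away from the critical points, let $\psi^s$ be the flow of $\nabla h_0/|\nabla h_0|^2$. For $w \notin R_\mu$ and small $q$, the implicit function theorem gives a unique small solution $s = s(w,q)$ of
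\[
h\left(E_i'(\psi^s(w),q)\right) = h_0(w) + |q|^2\, .
\]
It vanishes for $q = 0$, and for $w$ near the critical points. Multiply $s$ by a function of $w$ which is $0$ near $R_\mu$ and $1$ outside $R$, and put $E_i(w,q) = E_i'(\psi^{s(w,q)}(w),q)$. For small $\rho$ these are disjoint embeddings, and $\eta_i$ is supported in $R \times D^2_\rho$. The inequality $|d\eta_i(v)| < c$ holds for $q = 0$, and hence everywhere after decreasing $\rho$.
\end{proof}

\subsection{Tilting the detached sheet}\label{sub:tilt}

\begin{proof}[Proof of \cref{prp:displacement}]
Choose a function $\gamma_0(x,y)$ with compact support in $\{x > \frac{11}{4}\}$ which equals $y$ near $R$. Put $\gamma = c\gamma_0$, where $c > 0$ is so small that the first of the following two conditions holds:
\begin{equation}\label{eq:tilt}
|\dd_x \gamma| < \tfrac14 \kappa(t_0) \ \text{ everywhere}\, , \qquad d\gamma(v) = c \ \text{ on } R\, .
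\end{equation}
The second one is automatic. Apply \cref{lma:charts} with this $c$. Then choose $\varepsilon$ so small that $Q_\varepsilon$ lies in the interior of $\varDelta \times D^2_\rho$.

Let $L_\sigma \subset T^\ast V$ be given by $\alpha_\sigma(\varSigma_\sigma)$ in each chart $E_i$, and by the zero section elsewhere. By \cref{lma:model} this is a smooth family of compact exact Lagrangian submanifolds which is constant near $\dd V$. Since $\dd_t \varphi_0 = -1$, the submanifold $L_0$ is a section. Hence $L_1$ is diffeomorphic to $V$ relative to a neighborhood of the boundary.

We now translate $L_1$ in the fibers. In each chart we translate the detached sheet $\mathcal T$ by the differential of
\[
h_0 + |q|^2 + \gamma = h \circ E_i + (\gamma - \eta_i)\, ,
\]
and we translate the rest of $L_1$ by $dh$. The function $\gamma - \eta_i$ is supported over a compact subset of $\{x > \frac{11}{4}\}$, and $\mathcal T$ is open and closed in the part of $\varSigma_1$ over $\{x > \frac{11}{4}\}$. So the result is a smooth map $F \co L_1 \to T^\ast V$. It is an exact Lagrangian immersion, with a primitive obtained by adding these functions to a primitive on $L_1$. It agrees with $dh$ near $\dd V$.

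\emph{The map $F$ is injective.} Two points with the same image lie in the same fiber. Since $L_1$ is embedded, they must have been translated by different covectors. So they lie over $\{x > \frac{11}{4}\}$ in one of the charts, one of them in $\mathcal T$ and the other in the zero section. The difference of their images is
\[
\alpha_1 + d\gamma - d\eta_i\, .
\]
If $(x,y) \notin R$, then $d\eta_i = 0$. By \eqref{eq:detached} and \eqref{eq:tilt}, the value of the difference on $\dd_x$ is then larger than $\frac14 \kappa(t_0)$. If $(x,y) \in R$, then its value on $v$ is $c - d\eta_i(v) > 0$. In both cases the difference is non-zero.

\emph{The image of $F$ misses the zero section.} Outside the charts the image is the graph of $dh$. The same holds for the points over $\{x > \frac{11}{4}\}$ which are not in $\mathcal T$. The function $h$ has no critical points in these regions. Every other point is mapped to a covector of the form
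\[
\alpha_1 + dh_0 + 2q \cdot dq + d\gamma\, .
\]
Suppose that this covector vanishes. Its $dq$-component is $2(1+\kappa(t)/\varepsilon)q$, so $q = 0$.

If $x \geq \frac52$, then by \eqref{eq:px}, \eqref{eq:t0} and \eqref{eq:tilt} its value on $\dd_x$ is
\[
\tfrac12 \kappa(t) + \zeta'(x)\vartheta(t) - 1 + \dd_x \gamma < \tfrac12 + \tfrac14 - 1 + \tfrac14 = 0\, .
\]
If $x \leq \frac52$, then $\zeta$ and $\gamma$ do not contribute, and $t = \delta(x,y)$. The covector is $dh_0 - \kappa(\delta)\,d\delta$. Its value on $\dd_y$ is $(\kappa(\delta) - 2)y$, which forces $y = 0$. But then its value on $\dd_x$ is negative by \eqref{eq:no_critical}. In both cases we have a contradiction.
\end{proof}

\section{The doubled manifold is an exact Lagrangian}\label{sec:embedding}
In this section we finish the proof of \cref{thm:A}. Let $X_0 = X^\circ \cup_Y C_0$, let $V$ be a cancelling cobordism from $N$ to $Y$, and let $g \co V \to X_0$ extend the inclusion of $Y$. Let $\widehat X$ be as in \eqref{eq:double}.

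\begin{prp}\label{prp:embedding}
There is an exact Lagrangian embedding $\widehat X \to T^\ast X_0$ whose projection to $X_0$ is homotopic to $\widehat g$ relative to the boundary. Near the boundary it is the inclusion of the zero section, and it has a primitive which vanishes there.
\end{prp}

\subsection{Attaching $V$ to the zero section}
Choose a neighborhood $Y \times (-1,1) \subset X_0$ of $Y$, with coordinate $s$ such that $s \leq 0$ on $X^\circ$. Its cotangent bundle is $T^\ast Y \times T^\ast(-1,1)$, and we write $(s,p_s)$ for the coordinates on the second factor.

Let $h$ be the function of \cref{prp:displacement}, so that $h|_Y = 4$. Add an external collar to obtain $V^+ = (Y \times [0,1]) \cup V$, where $Y \times \{1\}$ is glued to $Y \subset V$. The coordinate $r$ of the collar extends to a neighborhood of $Y$ in $V$ by $r = 5-h$.

\begin{lma}\label{lma:fin}
There is an exact Lagrangian embedding $j \co V^+ \to T^\ast(\Int X_0)$ with the following properties.
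\begin{enumerate}[(1)]
\item Near $Y \times [0,1]$ it is the product of the zero section of $T^\ast Y$ with the curve $(s,p_s) = (0,r)$.
\item It meets the zero section only along $Y \times \{0\}$.
\item The map $\pi \circ j|_V$ is homotopic to $g$ relative to $Y$.
\end{enumerate}
\end{lma}
\begin{proof}
We use the relative form of the Gromov--Lees theorem \cite{Lee76}, see \cite[Chapter 16]{EM02}. It says the following. Let $f$ be a map from a $4$-manifold to the cotangent bundle of a $4$-manifold, which is an exact Lagrangian immersion near a closed subset. Suppose that the complexified differential of $f$ near this subset extends to a complex isomorphism from the complexified tangent bundle of the source to the pullback of the tangent bundle of the target. Then $f$ is homotopic, relative to a neighborhood of the subset, to an exact Lagrangian immersion.

Choose a map $f \co V^+ \to T^\ast(\Int X_0)$ satisfying (1) and (3). The obstructions to extending the bundle isomorphism lie in the groups $H^{i+1}(V,Y;\pi_i(GL_4(\CC)))$, which vanish by \eqref{eq:acyclic}. We get an exact Lagrangian immersion satisfying (1) and (3).

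After a generic exact perturbation away from the collar, it has finitely many double points, and finitely many intersection points with the zero section apart from $Y \times \{0\}$. The collar is embedded, so each double point has a preimage outside the collar. Thus there is a finite set in $\Int V$ whose removal leaves an injective immersion satisfying (2). Join the points of this set to $N$ by disjoint arcs in $V \smallsetminus Y$. There is an embedding $V^+ \to V^+$ which misses the arcs and is isotopic to the identity relative to a neighborhood of the collar. Composing with it gives $j$.
\end{proof}

\subsection{Doubling}

\begin{proof}[Proof of \cref{prp:embedding}]
By the relative Lagrangian neighborhood theorem, $j|_V$ extends to a symplectic embedding of a neighborhood of the zero section of $T^\ast V$. We may assume that near $Y$ it is the product of the identity of $T^\ast Y$ with the map $(r,p_r) \mapsto (s,p_s) = (-p_r,r)$.

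Let $L \subset T^\ast V$ be the Lagrangian of \cref{prp:displacement}. Scale it in the fibers by a small number $\nu > 0$, and map it into $T^\ast X_0$. We obtain a Lagrangian $L^\nu$ which is diffeomorphic to $V$ and disjoint from $j(V)$. Near $Y$, the Lagrangians $j(V)$ and $L^\nu$ are the products of the zero section of $T^\ast Y$ with vertical segments starting at $(s,p_s) = (0,1)$ and $(\nu,1)$ respectively.

Remove $Y \times (0,\nu)$ from the zero section of $T^\ast X_0$. Add $j(V)$ and $L^\nu$, together with the products of the zero section of $T^\ast Y$ with the segments
\[
\{s = 0,\ 0 \leq p_s \leq 1\} \quad \text{and} \quad \{s = \nu,\ 0 \leq p_s \leq 1\}\, .
\]
Round the two corners in the $(s,p_s)$-plane.

Near $N$ we use $h$ as a collar coordinate, so that $T^\ast V = T^\ast N \times T^\ast \R$. There $j(V)$ and $L^\nu$ are the products of the zero section of $T^\ast N$ with the segments $\{p_h = 0\}$ and $\{p_h = \nu\}$. Shorten the two segments slightly and join their ends by a small U-shaped arc.

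The result is a Lagrangian immersion of $\widehat X$. It is injective for small $\nu$. Indeed, $j(V)$ and $L^\nu$ are embedded and disjoint. As $\nu \to 0$, they and the U-shaped piece converge to $j(V)$. All other pieces converge to the union of the zero section with $j(Y \times [0,1])$. By \cref{lma:fin}, this union meets $j(V)$ only along $j(Y \times \{1\})$, and there the pieces are explicit and do not intersect. The claim on the homotopy class follows from \cref{lma:fin}(3).

It remains to check exactness. On the neighborhood of $j(V)$, the difference between $\lambda$ and the Liouville form of $T^\ast V$ is closed. It is exact because $j$ is exact. Hence $\lambda$ is exact on $L^\nu$, and so on each of the four pieces of \eqref{eq:double}. These pieces are glued in a chain along connected hypersurfaces, so the primitives can be matched by adding constants. Since $X_0$ and $Y$ are connected, so is $X^\circ$. We may therefore take the primitive to vanish on the part of $X^\circ$ which lies in the zero section.
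\end{proof}

\begin{proof}[Proof of \cref{thm:A}]
Compose the diffeomorphism $\varTheta$ of \cref{prp:doubling} with the embedding of \cref{prp:embedding}.
\end{proof}

\section{Applications}\label{sec:applications}
We first note that \cref{thm:A} can be applied inside any Lagrangian. Then we combine it with smoothing theory and with known results on $4$-manifolds to prove \cref{thm:B,thm:C,thm:D}.

\begin{cor}\label{cor:replace}
Let $L$ be a Lagrangian submanifold of a symplectic $8$-manifold, let $X_0 \subset L$ be a compact connected submanifold of codimension zero, and let $X_1$ be $s$-cobordant to $X_0$. Then $(L \smallsetminus X_0) \cup X_1$ admits a Lagrangian embedding which agrees with $L$ outside an arbitrarily small neighborhood of $X_0$. It is exact if $L$ is exact.
\end{cor}
\begin{proof}
Scale the embedding of \cref{thm:A} in the fibers and insert it in a Weinstein neighborhood. Exactness is preserved because the primitive vanishes near $\dd X_1$.
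\end{proof}

\subsection{Smoothings of a topological manifold}\label{sub:smoothings}
Let $W$ be a compact topological $5$-manifold with a smooth structure on its boundary. By Kirby--Siebenmann \cite[Essays IV and V]{KS77}, the smooth structure extends over $W$ if and only if a class
\[
\ks(W,\dd W) \in H^4(W,\dd W;\Z/2) \cong H_1(W;\Z/2)
\]
vanishes. This class is additive under gluing of cobordisms. Moreover, Whitehead torsion is a topological invariant. So \cref{thm:A} applies to every topological $s$-cobordism between smooth $4$-manifolds for which this class vanishes.

\begin{proof}[Proof of \cref{thm:C}]
Two smoothings $X_0$ and $X_1$ give a smooth structure on $\dd(X \times [0,1])$. Let $d(X_0,X_1) \in H_1(X;\Z/2)$ be the obstruction to extending it. By additivity,
\[
d(X_0,X_1) = d(X_\ast,X_0) + d(X_\ast,X_1)
\]
for any fixed smoothing $X_\ast$. Divide the smoothings into classes according to the value of $d(X_\ast,\cdot)$. Two smoothings in the same class are smoothly $s$-cobordant, and \cref{thm:A} applies.
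\end{proof}

\begin{cor}\label{cor:all_groups}
For every finitely presented group $G$ there is a closed smooth $4$-manifold $X$ with $\pi_1(X) \cong G$ such that $T^\ast X$ contains infinitely many pairwise non-diffeomorphic closed exact Lagrangians.
\end{cor}
\begin{proof}
By \cite{Par07} there is a closed $4$-manifold with fundamental group $G$ which has infinitely many pairwise non-diffeomorphic smoothings. Infinitely many of them lie in one class of \cref{thm:C}. Let $X$ be one of these.
\end{proof}

\subsection{Diffeomorphism types of nearby Lagrangians}\label{sub:classification}

\begin{proof}[Proof of \cref{thm:B}]
A closed exact Lagrangian in $T^\ast X$ is homotopy equivalent to $X$ by \cite{Abo12b,Kra13,AK18}.

Conversely, let $L$ be a closed smooth $4$-manifold which is homotopy equivalent to $X$. Since $H_1(X;\Z/2) = 0$, both manifolds are orientable. Orient them compatibly. They then have isomorphic equivariant intersection forms and $w_2$-types. Their Kirby--Siebenmann invariants vanish because they are smooth. We claim that they are topologically $s$-cobordant.

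If $\pi_1(X)$ is cyclic, then it has odd order. Closed oriented topological $4$-manifolds with such a fundamental group are classified up to homeomorphism by the intersection form and the Kirby--Siebenmann invariant \cite{HK88,FQ90}. So $L$ is homeomorphic to $X$.

In the other case we use \cite[Theorem C]{HKT09}. It concerns groups with a finite $2$-dimensional classifying space, whose Whitehead group vanishes, and whose surgery assembly map is injective in degree $4$ and surjective in degree $5$. It says that closed oriented $4$-manifolds with such a fundamental group and equal Kirby--Siebenmann invariants are topologically $s$-cobordant, provided that there is an isometry of their equivariant intersection forms which respects the $w_2$-types. The conditions on the group follow from the Farrell--Jones conjectures, which hold for hyperbolic groups \cite{BLR08,BL12}. This proves the claim.

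The obstruction to smoothing the $s$-cobordism lies in $H_1(X;\Z/2) = 0$. So \cref{thm:A} gives an exact Lagrangian embedding of $L$.
\end{proof}

\subsection{Fillings of unit conormals}\label{sub:conormals}
Let $K \subset S^4$ be a closed connected surface. By an \emph{exact Lagrangian filling} of $\varLambda_K$ we mean an exact Lagrangian in $T^\ast S^4$ which agrees with the conormal bundle of $K$ outside a compact set. Lagrangian surgery of the conormal bundle and the zero section along $K$ gives such a filling $M_K$, which is diffeomorphic to $S^4 \smallsetminus K$, see \cite{AENV14} and \cite[Section 3.1]{Asp19}. It is the union of the exterior $E_K$ of $K$ with a cylindrical end.

\begin{proof}[Proof of \cref{thm:D}]
Finashin--Kreck--Viro \cite{FKV88} constructed surfaces $K_1,K_2,\ldots \subset S^4$ with the following properties. Each is a connected sum of ten projective planes, and $\pi_1(S^4 \smallsetminus K_i) \cong \Z/2$. Any two of the pairs $(S^4,K_i)$ are related by a homeomorphism which is a diffeomorphism near the surfaces. The double covers of $S^4$ branched along the $K_i$ are pairwise non-diffeomorphic.

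The exteriors $E_{K_i}$ are therefore smoothings of one topological manifold, and they agree near the boundary. By the proof of \cref{thm:C}, after passing to a subsequence they are all $s$-cobordant to $E_{K_1}$. Put $K = K_1$ and apply \cref{cor:replace} to $E_K \subset M_K$. For each $i$ we get an exact Lagrangian filling $M_i$ of $\varLambda_K$ which is the union of $E_{K_i}$ with a cylindrical end. All of these are homeomorphic to $S^4 \smallsetminus K$.

As usual, we compare fillings as compact manifolds with boundary, after truncating their ends. Suppose that $E_{K_i}$ and $E_{K_j}$ are diffeomorphic. Their boundaries are circle bundles over surfaces of negative Euler characteristic, so the induced diffeomorphism of the boundaries is isotopic to one which preserves the fibers \cite{Wal67,Wal68}. Since $\operatorname{Diff}(S^1) \simeq O(2)$, we may take it to be orthogonal on each fiber. It then extends over the disk bundles, and gives a diffeomorphism $(S^4,K_i) \to (S^4,K_j)$. This lifts to the double branched covers, so $i = j$.
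\end{proof}

\appendix
\section{Concordance to a link in cancelling position}\label{sec:concordance}
For knots in $S^1 \times S^2$ the following lemma is proved in \cite{Yil18,DNPR18}. We include a proof since we need a version for links which is trivial along an arc. It uses the tubing construction of Norman \cite{Nor69}.

\begin{lma}\label{lma:concordance}
Let $N'$ be a closed $3$-manifold containing disjoint embedded spheres $S_1,\ldots,S_m$. Let $K^0_i \co S^1 \to N'$ and $K_i \co S^1 \to N'$, for $1 \leq i \leq m$, be the components of two links. Assume that $K_i^0$ meets $S_i$ transversely in one point and misses the other spheres, and that $K_i$ is homotopic to $K^0_i$. Let $I \subset S^1$ be a closed arc.

After an isotopy of the link $\bigcup_i K_i$, there are disjoint embeddings $c_i \co S^1 \times [0,1] \to N' \times [0,1]$ such that
\[
c_i(\theta,\tau) = \begin{cases}
(K_i^0(\theta),\tau), & \text{if $\tau$ is near $0$ or $\theta \in I$,} \\
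(K_i(\theta),\tau), & \text{if $\tau$ is near $1$,}
\end{cases}
\]
and such that $S^1 \times (0,1)$ is mapped into $N' \times (0,1)$.
\end{lma}
\begin{proof}
Choose $\theta_0 \in I$. By an ambient isotopy, move the points $K_i(\theta_0)$ along the tracks of the homotopies to the points $K_i^0(\theta_0)$. After this, $K_i$ and $K^0_i$ are homotopic as based loops. By a further isotopy fixing these points, arrange that $K_i = K_i^0$ on a slightly larger arc $I' \supset I$. Since $I'$ is contractible, there are then homotopies which are constant on $I'$.

Take the homotopies to be stationary near both ends and otherwise generic. Their traces are immersed annuli $c_i$ satisfying the displayed conditions, with finitely many transverse double points in total. We remove the double points one at a time.

The strips $c_i(I' \times [0,1])$ are embedded and disjoint. So at a given double point at least one sheet lies outside the strips. Call it the first sheet, and let $c_j$ be the annulus containing the second sheet. Choose $\tau_0 > 0$ so small that the union of the annuli meets $N' \times [0,2\tau_0]$ in the product $\bigcup_i K_i^0 \times [0,2\tau_0]$. Then the sphere $S_j \times \{\tau_0\}$ meets the annuli transversely in a single point, which lies on $c_j$. Join the double point to this point by an embedded arc on $c_j$ which starts on the second sheet and avoids all other preimages of double points.

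Remove a small disk from the first sheet and a small disk from the sphere, centered at the two ends of the arc. Join the resulting boundary circles by the normal circle bundle of $c_j$ over the arc. This replaces the annulus containing the first sheet by its connected sum with a sphere. So it is again an annulus, and its parametrization changes only on a small disk away from the strip and the ends. The chosen double point has disappeared and no new one has been created. After finitely many steps the annuli are embedded and disjoint.
\end{proof}

\begin{thebibliography}{BKKPR21}

\bibitem[Abo12a]{Abo12a} M.~Abouzaid. Framed bordism and Lagrangian embeddings of exotic spheres. \emph{Ann. of Math.} 175 (2012), 71--185.

\bibitem[Abo12b]{Abo12b} M.~Abouzaid. Nearby Lagrangians with vanishing Maslov class. \emph{Invent. Math.} 189 (2012), 251--313.

\bibitem[AK18]{AK18} M.~Abouzaid and T.~Kragh. Simple homotopy equivalence of nearby Lagrangians. \emph{Acta Math.} 220 (2018), 207--237.

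\bibitem[AENV14]{AENV14} M.~Aganagic, T.~Ekholm, L.~Ng and C.~Vafa. Topological strings, D-model, and knot contact homology. \emph{Adv. Theor. Math. Phys.} 18 (2014), 827--956.

\bibitem[Asp19]{Asp19} J.~Asplund. Fiber Floer cohomology and conormal stops. arXiv:1912.02547, 2019.

\bibitem[BL12]{BL12} A.~Bartels and W.~L\"uck. The Borel conjecture for hyperbolic and CAT(0)-groups. \emph{Ann. of Math.} 175 (2012), 631--689.

\bibitem[BLR08]{BLR08} A.~Bartels, W.~L\"uck and H.~Reich. The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups. \emph{Invent. Math.} 172 (2008), 29--70.

\bibitem[BKKPR21]{BKKPR21} S.~Behrens, B.~Kalm\'ar, M.~H.~Kim, M.~Powell and A.~Ray, editors. \emph{The disc embedding theorem}. Oxford University Press, 2021.

\bibitem[Cas86]{Cas86} A.~Casson. Three lectures on new infinite constructions in $4$-dimensional manifolds. In \emph{\`A la recherche de la topologie perdue}, Progr. Math. 62, Birkh\"auser, 1986.

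\bibitem[CFHS96]{CFHS96} C.~Curtis, M.~Freedman, W.-C.~Hsiang and R.~Stong. A decomposition theorem for $h$-cobordant smooth simply-connected compact $4$-manifolds. \emph{Invent. Math.} 123 (1996), 343--348.

\bibitem[DNPR18]{DNPR18} C.~Davis, M.~Nagel, J.~Park and A.~Ray. Concordance of knots in $S^1 \times S^2$. \emph{J. Lond. Math. Soc.} 98 (2018), 59--84.

\bibitem[EKS16]{EKS16} T.~Ekholm, T.~Kragh and I.~Smith. Lagrangian exotic spheres. \emph{J. Topol. Anal.} 8 (2016), 375--397.

\bibitem[EG98]{EG98} Y.~Eliashberg and M.~Gromov. Lagrangian intersection theory: finite-dimensional approach. In \emph{Geometry of differential equations}, Amer. Math. Soc. Transl. Ser.~2, 186, 1998.

\bibitem[EM02]{EM02} Y.~Eliashberg and N.~Mishachev. \emph{Introduction to the $h$-principle}. Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem[FKV88]{FKV88} S.~Finashin, M.~Kreck and O.~Viro. Non-diffeomorphic but homeomorphic knottings of surfaces in the $4$-sphere. In \emph{Topology and geometry, Rohlin Seminar}, Lecture Notes in Math. 1346, Springer, 1988.

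\bibitem[FQ90]{FQ90} M.~Freedman and F.~Quinn. \emph{Topology of $4$-manifolds}. Princeton University Press, 1990.

\bibitem[HK88]{HK88} I.~Hambleton and M.~Kreck. On the classification of topological $4$-manifolds with finite fundamental group. \emph{Math. Ann.} 280 (1988), 85--104.

\bibitem[HKT09]{HKT09} I.~Hambleton, M.~Kreck and P.~Teichner. Topological $4$-manifolds with geometrically two-dimensional fundamental groups. \emph{J. Topol. Anal.} 1 (2009), 123--151.

\bibitem[Kir96]{Kir96} R.~Kirby. Akbulut's corks and $h$-cobordisms of smooth, simply connected $4$-manifolds. \emph{Turkish J. Math.} 20 (1996), 85--93.

\bibitem[KS77]{KS77} R.~Kirby and L.~Siebenmann. \emph{Foundational essays on topological manifolds, smoothings, and triangulations}. Princeton University Press, 1977.

\bibitem[Kra13]{Kra13} T.~Kragh. Parametrized ring-spectra and the nearby Lagrangian conjecture. With an appendix by M.~Abouzaid. \emph{Geom. Topol.} 17 (2013), 639--731.

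\bibitem[Lau14]{Lau14} F.~Laudenbach. A proof of Morse's theorem about the cancellation of critical points. \emph{C. R. Math. Acad. Sci. Paris} 351 (2013), 483--488.

\bibitem[Lee76]{Lee76} J.~A.~Lees. On the classification of Lagrange immersions. \emph{Duke Math. J.} 43 (1976), 217--224.

\bibitem[Mat96]{Mat96} R.~Matveyev. A decomposition of smooth simply-connected $h$-cobordant $4$-manifolds. \emph{J. Differential Geom.} 44 (1996), 571--582.

\bibitem[Nor69]{Nor69} R.~A.~Norman. Dehn's lemma for certain $4$-manifolds. \emph{Invent. Math.} 7 (1969), 143--147.

\bibitem[OAI26]{OAI26} OpenAI. A counterexample to the nearby Lagrangian conjecture. Preprint, github.com/openai/math, 2026.

\bibitem[Par07]{Par07} J.~Park. The geography of symplectic $4$-manifolds with an arbitrary fundamental group. \emph{Proc. Amer. Math. Soc.} 135 (2007), 2301--2307.

\bibitem[Wal67]{Wal67} F.~Waldhausen. Eine Klasse von $3$-dimensionalen Mannigfaltigkeiten II. \emph{Invent. Math.} 4 (1967), 87--117.

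\bibitem[Wal68]{Wal68} F.~Waldhausen. On irreducible $3$-manifolds which are sufficiently large. \emph{Ann. of Math.} 87 (1968), 56--88.

\bibitem[Yil18]{Yil18} E.~Z.~Yildiz. A note on knot concordance. \emph{Algebr. Geom. Topol.} 18 (2018), 3119--3128.

\end{thebibliography}
\end{document}
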